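# Families of Poincaré-Einstein metrics splitting off a piece of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct continuous families of Poincaré-Einstein metrics on a fixed $4$-manifold which break along a cusp into a complete Einstein manifold of finite volume and a Poincaré-Einstein manifold, while their conformal infinities converge smoothly. This answers a question of Alvarado, Ozuch and Santiago. The finite volume piece is the Kähler-Einstein complement of a curve, for instance any Fermat curve of degree at least $4$. The gluing has an obstruction, which does not vanish for the explicit Poincaré-Einstein cusps. We remove it by breaking the circle symmetry of the conformal infinity.

## Introduction

A metric is *Einstein* if $\operatorname{Ric}(g)=\Lambda g$ for a constant $\Lambda$. An Einstein metric on the interior of a compact manifold with boundary is *Poincaré-Einstein* if $\rho^2g$ extends to a metric up to the boundary, where $\rho$ is a boundary defining function. The conformal class induced on the boundary is its *conformal infinity*. The existence theory for these metrics depends on knowing how they can degenerate while the conformal infinity stays under control.

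In dimension $4$, the formation of orbifold singularities is described by a gluing theory with known obstructions [Bi2, Oz]. Much less is known about cusps.

**Question 0.1** ([An2])**.** Can cusps form inside one connected component of the moduli space of Poincaré-Einstein metrics on a fixed manifold?

Dehn filling [An3, Ba] produces *sequences* of Poincaré-Einstein metrics forming cusps [Cr, LL]. Continuous families on $\mathbb R^4$ were found by Alvarado, Ozuch and Santiago [AOS]. Their cusps reach the conformal infinity, which degenerates too, and all the limiting pieces have infinite volume. They left the following problem open.

**Question 0.2** ([AOS])**.** Can a continuous family of Poincaré-Einstein metrics form a cusp that cuts the manifold into a complete piece of *finite volume* and a complete Poincaré-Einstein piece?

As they observe, Bochner's formula excludes bounded Killing fields on the finite volume piece, so an explicit ansatz is unlikely to work. We give a positive answer by gluing.

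### Families losing a piece of finite volume

Let $X$ be a smooth projective surface and $D\subset X$ a smooth connected curve, with $K_X+D$ ample and $D^2>0$. Then $X\setminus D$ has a complete Kähler-Einstein metric of finite volume [Kob, TY]. We call $(X,D)$ *admissible* if there is a finite group $\Gamma$ of holomorphic and antiholomorphic automorphisms of the pair, not all holomorphic, whose holomorphic subgroup $\Gamma_0$ satisfies:

- **(A1)** $D/\Gamma_0$ is a sphere, and $D\to D/\Gamma_0$ has exactly three branch values;
- **(A2)** $H^1(X,T_X(-\log D))^{\Gamma_0}=0$.

Every Fermat curve of degree $d\geq4$ in $\mathbb{CP}^2$ is admissible, see Section 1.4.

**Theorem 0.3** (Section 4)**.** *Let $(X,D)$ be admissible, and let $M$ be the complement of an open tubular neighborhood of $D$. There is a continuous family $(g_\ell)_{0<\ell<\ell_0}$ of Poincaré-Einstein metrics on the interior of $M$ with the following behavior as $\ell\to0$.*

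1. *The conformal infinities converge in $C^\infty$ to a smooth conformal class $\mathfrak c$ on $\partial M$.*
2. *A separating neck becomes infinitely long and collapses with bounded curvature.*
3. *On one side of the neck, $g_\ell$ converges to the complete finite volume Kähler-Einstein metric of $X\setminus D$.*
4. *On the other side, $g_\ell$ converges to a complete Einstein metric on $\mathbb R\times\partial M$ with one cusp and one Poincaré-Einstein end, whose conformal infinity is $\mathfrak c$.*

*The convergence is smooth in the pointed Cheeger-Gromov sense, and the renormalized volume stays bounded.*

The family is continuous in $C^\infty$ on compact sets, and in $C^2$ up to the boundary after compactification. It therefore also answers Question 0.1 with a conformal infinity that does not degenerate: the map sending a metric to its conformal infinity is not proper on a single path component. Lifting the Fermat examples to the affine surfaces $\{z_1^d+z_2^d+z_3^d=1\}$ gives simply connected examples.

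### The charge of a cusp

Our cusps are bundles of two-dimensional hyperbolic cusps over $D$. The rate at which the area of $D$ approaches its limit defines a number, the *charge* (Definition 1.1). Two cusps can be joined by our gluing only if their charges add up to zero (Remark 4.2).

The Kähler-Einstein cusp has charge $-1$. The explicit Poincaré-Einstein cusps, of Taub-NUT-AdS type, have charge $\sqrt{1+z}$ with $z>0$, so none of them can be used. The main step is to get below this bound.

**Theorem 0.4** (Section 3)**.** *There is a family of complete Einstein metrics on $\mathbb R\times\partial M$, each with one Poincaré-Einstein end and one cusp, whose charge crosses the value $1$ transversally.*

We deform the conformal infinity of an explicit metric by an amount $\varepsilon$, in a direction that is not invariant under the circle action. This lowers the square of the charge by at least $c\varepsilon^2$, so we need $\varepsilon\lesssim\sqrt z$. The explicit metrics degenerate as $z\to0$, but we show that the deformation exists for $|\varepsilon|\lesssim z^s$ with $s$ small, which is enough.

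**Remark 0.5.** Among closed Kähler-Einstein manifolds, cusps form along normal crossing degenerations [Ti], and complex hyperbolic cusps form in the families of [FHJ]. Anderson [An4] asked whether cusps modelled on products of surfaces can be resolved. Li and Liu [LL] constructed infinite-dimensional families of circle-invariant Poincaré-Einstein metrics with cusps of the type studied here, but without a finite volume piece. Our obstruction plays the role of Biquard's orbifold obstruction [Bi2]. It has a counterpart in Jackiw-Teitelboim gravity, where the charge is the coefficient of the dilaton, and the dilaton cannot grow towards both ends of a wormhole in the absence of matter [MQ].

The group $\Gamma$ serves to reduce the obstruction to one real number. We do not know how to remove it.

**Question 0.6.** Does Theorem 0.3 hold for every smooth ample curve with $K_X+D$ ample? Can a piece of finite volume split off from $\mathbb R^4$?

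## 1. The metrics considered

We normalize $\operatorname{Ric}=-g$ and write $E(g)=\operatorname{Ric}(g)+g$. Dividing a metric by $3$ gives the usual normalization. All tensors are $\Gamma$-invariant, and all bounds $O(\cdot)$ hold for every covariant derivative as well.

### 1.1 Ricci curvature over a circle bundle

The curve $D$ has genus $\mathsf g\geq2$ by adjunction. Let $\gamma$ be its hyperbolic metric, $N$ its normal bundle, and $\kappa=D^2/(2\mathsf g-2)$. Let $Y\cong\partial M$ be the unit circle bundle of $N^{-1}$ for a Hermitian metric of constant curvature. Let $\eta$ be $\kappa^{-1}$ times the connection form, so that $d\eta=\mathrm{vol}_\gamma$. We write $T$ for the vertical field with $\eta(T)=1$, and $J$ for the complex structure of $H=\ker\eta$. The group $\Gamma$ acts on $Y$ and preserves $\gamma$. Its antiholomorphic elements reverse the sign of $\eta$.

Consider a metric
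$$g=dt^2+a(t)^2\eta^2+b(t)^2\gamma_t,\tag{1.1}$$
where the $\gamma_t$ are metrics on $H$ with area form $d\eta$. Put $e_0=\partial_t$ and $e_1=T/a$. The endomorphisms
$$\sigma=\tfrac12\gamma_t^{-1}\partial_t\gamma_t,\qquad A=\tfrac12\gamma_t^{-1}\mathcal L_T\gamma_t$$
of $H$ are trace-free. The structure equations give the Ricci curvature of a slice $\{t\}\times Y$:
$$\begin{gathered}\operatorname{Ric}_t(e_1,e_1)=\frac{a^2}{2b^4}-\frac{|A|^2}{a^2},\qquad \operatorname{Ric}_t(e_1,\cdot)|_H=\frac{\operatorname{div}A}{a},\\ \operatorname{Ric}_t|_H=\Big(\frac{K_t}{b^2}-\frac{a^2}{2b^4}\Big)\mathrm{Id}-\frac{\mathcal L_TA}{a^2}-\frac{JA}{b^2}.\end{gathered}\tag{1.2}$$
Here the last formula is an equality of endomorphisms, and $K_t$ is the Webster curvature of $\gamma_t$, equal to $-1$ for $\gamma$. The shape operator of the slice is $S=\operatorname{diag}\big(\frac{a'}a,\frac{b'}b\mathrm{Id}+\sigma\big)$, and
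$$\begin{gathered}\operatorname{Ric}(e_0,e_0)=-\operatorname{tr}S'-|S|^2,\qquad \operatorname{Ric}(e_0,\cdot)|_{TY}=\operatorname{div}S-d\operatorname{tr}S,\\ \operatorname{Ric}|_{TY}=\operatorname{Ric}_t-S'-(\operatorname{tr}S)S.\end{gathered}\tag{1.3}$$
In particular, writing $E_{ii}=E(e_i,e_i)$,
$$E_{00}-E_{11}=-\frac{2b''}{b}+\frac{2a'b'}{ab}-\frac{a^2}{2b^4}-|\sigma|^2+\frac{|A|^2}{a^2}.\tag{1.4}$$
Define
$$P=\frac{(b^2)'}{a},\qquad q=\frac{P^2-1}{b^2}.$$
Differentiating $q$ and using (1.4) gives the identity behind Theorem 0.4:
$$q'=-\frac{2P}{a}\Big(E_{00}-E_{11}+|\sigma|^2-\frac{|A|^2}{a^2}\Big).\tag{1.5}$$

### 1.2 Cusps and collars

Our two models are
$$\hat g=dt^2+r^2\eta^2+\gamma,\qquad r=e^t\ \ \text{(cusp)},\qquad r=\ell\cosh t\ \ \text{(collar)}.$$
We write $\hat g_\ell$ for the collar. Both satisfy $E(\hat g)=O(r^2)$. We fix $\delta\in(0,\frac12)$ as in Lemma A.1.

**Definition 1.1.** An end $(-\infty,t_0]\times Y$ is a *cusp of charge $p$* if, for some constants $\alpha,\beta$,
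$$g=\hat g+r\,(\alpha\,dt^2+\beta\,r^2\eta^2+p\,\gamma)+O(r^{1+\delta}),\qquad r=e^t.$$

### 1.3 The explicit Poincaré-Einstein cusps

For $z\in[0,1]$, put $P=\sqrt{1+zx}$ and $P_0=\sqrt{1+z}$. On $W=(1,\infty)\times Y$ consider
$$g_z=\frac{dx^2}{P^2F}+F\eta^2+x\gamma,$$
$$F=\frac Px\int_1^x\frac{2v(v-1)}{(1+zv)^{3/2}}\,dv=\frac{4(x-1)^2}{3x(P+P_0)^2}\Big(x+\frac{2(1+x+zx)}{1+P_0P}\Big).$$
These are the extremal Taub-NUT-AdS metrics with hyperbolic base [PP, CEJM], and they are Einstein. They have the form (1.1) with $a^2=F$, $b^2=x$ and $q\equiv z$. For $z=0$ the metric is Kähler, and the same formula defines a Kähler-Einstein metric for $x$ slightly less than $1$.

The following properties are read off from $F$. The constants are uniform in $z\in(0,1]$.

- We have $dt\asymp dx/(x-1)$ and $a\asymp(x-1)/P$. Hence $\sqrt x\lesssim a\lesssim x$ for $x\geq2$. The functions $a'/a$, $b'/b$ and $a/b^2$ are bounded with all their $t$-derivatives.
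- If $t$ is normalized by $ae^{-t}\to1$, the end $x\to1$ is a cusp of charge $P_0$.
- The end $x\to\infty$ is Poincaré-Einstein, with defining function $x^{-1/2}$ and conformal infinity $[\frac4{3z}\eta^2+\gamma]$.

The two halves of the Weyl curvature have eigenvalues $\frac{m_\pm}3(-2,1,1)$, where
$$m_+=\Big(\frac{P_0+1}{P+1}\Big)^3\leq1,\qquad m_-=\Big(\frac{P+1}{(P_0+1)x}\Big)^3\leq x^{-3/2}.\tag{1.6}$$
Thus the sectional curvature is bounded and negative. Geodesic loops are then homotopically nontrivial, so the injectivity radius is bounded below outside the cusp, uniformly in $z$.

### 1.4 The Kähler-Einstein piece

Let $g_V$ be the complete Kähler-Einstein metric of $V=X\setminus D$. The following is proved in Appendix A.

**Proposition 1.2.** *The end of $(V,g_V)$ is a cusp of charge $-1$.*

We check that the Fermat curve of degree $d\geq4$ is admissible. Let $\Gamma_0=(\mathbb Z/d)^2$ act by scaling the coordinates, and let $\Gamma$ be generated by $\Gamma_0$ and complex conjugation. The quotient $D/\Gamma_0$ is a line with three branch values, which is (A1). It follows that $H^1(D,T_D)^{\Gamma_0}=0$. Now (A2) follows from the exact sequence
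$$0\to T_X(-D)\to T_X(-\log D)\to T_D\to0$$
and the vanishing of $H^1(\mathbb{CP}^2,T(-d))$ for $d\neq3$.

### 1.5 The glued metrics

Let $g$ be an Einstein metric on $W$ with a cusp. Denote the cusp coordinates of $V$ and $W$ by $t_V$ and $t_W$, and identify both cusps with parts of the collar by
$$t_V=-t+\log(\ell/2),\qquad t_W=t+\log(\ell/2).$$
Let $\chi_0$ be a cutoff function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $t\geq0$ set
$$g_V\#_\ell g=\chi g+(1-\chi)\hat g_\ell,\qquad \chi=\chi_0(t_W-\tfrac12\log\ell),$$
and do the same with $g_V$ for $t\leq0$. This defines a metric on the interior of $M$.

Where $r\gtrsim\ell^{1/2}$, the collar and cusp models differ by $O(\ell)=O(r^2)$. Therefore
$$g_V\#_\ell g=\hat g_\ell+O(r)\quad\text{on the neck }\{r\leq r_0\},\tag{1.7}$$
for a small fixed $r_0$. The tensor $E(g_V\#_\ell g)$ is $O(r)$ in the two transition zones, where $r\asymp\ell^{1/2}$. It is $O(r^2)$ between them and zero elsewhere.

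## 2. The linearized Einstein operator

Let $L=\nabla^*\nabla-2\mathring R$ act on symmetric $2$-tensors, with the convention $\mathring Rg=\operatorname{Ric}$. Put $Q(h)=\langle Lh,h\rangle_{L^2}$. We will often use the localization formula
$$Q(h)=\sum_iQ(\chi_ih)-\int\sum_i|d\chi_i|^2|h|^2,\qquad\text{if }\sum_i\chi_i^2=1.\tag{2.1}$$

### 2.1 On a cusp or a collar

A circle-invariant tensor, written in the coframe $(dt,r\eta,H^*)$, is a family of tensors on $D$ depending on $t$. On such tensors, $L_{\hat g}$ differs by an operator with coefficients $O(r)$ from the operator of the product of $D$ with a hyperbolic surface:
$$L_0=-\partial_t^2-\frac{r'}r\partial_t+U.$$
Here $U$ acts on $D$ as follows, with $\Delta\geq0$.

| components | $U$ |
|---|---|
| $dt^2+r^2\eta^2$ and $\gamma$ | $\Delta+2$ |
| $dt^2-r^2\eta^2$ and $dt\cdot r\eta$ | $\Delta+4(r'/r)^2-2$ |
| $dt\cdot H^*$ and $r\eta\cdot H^*$ | $\nabla^*\nabla+(r'/r)^2$ |
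| trace-free on $H$ | $\nabla^*\nabla-2$ |

Let $\lambda_1>0$ be the first nonzero eigenvalue of $\Delta$. By (A1), $D$ has no invariant holomorphic $1$-forms or quadratic differentials. So invariant $1$-forms and trace-free tensors are spanned by gradients and trace-free Hessians of nonconstant eigenfunctions, together with their rotations. This gives $\nabla^*\nabla\geq1+\lambda_1$ in the third row and $U\geq2+\lambda_1$ in the fourth. A constant multiple of $dt\cdot r\eta$ is odd under the antiholomorphic elements of $\Gamma$, so it does not occur.

On the cusp we conclude:
$$U=2\ \text{ on }\operatorname{span}(dt^2,r^2\eta^2,\gamma),\qquad U\geq2+\lambda_1\ \text{ on the orthogonal complement}.\tag{2.2}$$
On the collar, $L_0$ annihilates the tensor which changes $\ell$,
$$\Theta=\cosh^{-2}t\,(dt^2-r^2\eta^2).$$
It is trace-free and divergence-free for the product metric. Let $\Theta_0$ be $\Theta$ times a fixed nonzero, nonnegative function of $t$ supported in $[-1,1]$.

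**Lemma 2.1.** *Let $g=\hat g+O(r)$. There are $r_0,t_0,c>0$, independent of $\ell$, such that the following hold for $h$ compactly supported in $\{r\leq r_0\}$.*

*(a) $Q(h)\geq\frac{11}5\|h\|^2$ on the cusp, and on the collar if $h$ is supported in $\{|t|\geq t_0\}$.*

*(b) $Q(h)+\ell^{-1}\langle h,\Theta_0\rangle^2\geq c\|h\|^2$ on the collar.*

*Proof.* Replacing $g$ by $\hat g$ changes $Q(h)$ by at most $Cr_0\|h\|_{H^1}^2$. The circle acts by isometries of $\hat g$, so $Q_{\hat g}$ splits between the circle average $\bar h$ and $h-\bar h$. The Poincaré inequality on the fibers gives
$$Q_{\hat g}(h-\bar h)\geq(c\,r_0^{-2}-C)\|h-\bar h\|^2.$$
On $\bar h$ we may replace $L_{\hat g}$ by $L_0$, again with an error $Cr_0\|\bar h\|_{H^1}^2$. The $H^1$ norm is controlled by $Q+C\|\cdot\|^2$, so all these errors are absorbed once the inequalities are proved for $L_0$, with $\frac94-o(1)$ in (a).

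For both models, Hardy's inequality reads $\int f'^2r\,dt\geq\frac14\int f^2r\,dt$. We have $U\geq2$ on the cusp and $U\geq2-4\cosh^{-2}t$ on the collar. This proves (a).

For (b), note that
$$\int\big(f'^2+(4\tanh^2t-2)f^2\big)\cosh t\,dt=\int(f'+2f\tanh t)^2\cosh t\,dt.$$
Hence $L_0\geq\min(1,\lambda_1)$, except on tensors $f(t)(dt^2-r^2\eta^2)$. On these, $L_0$ is a nonnegative ordinary differential operator independent of $\ell$. Its essential spectrum is $[\frac94,\infty)$ and its kernel is $\mathbb R\Theta$. Since $\langle\Theta,\Theta_0\rangle>0$, the rank one term makes it coercive. The factor $\ell^{-1}$ compensates for the factor $\ell$ in the volume form. ∎

### 2.2 On the two pieces

**Lemma 2.2.** *There is $c>0$ such that $Q(h)\geq c\|h\|^2$ on $(V,g_V)$, and on $(W,g_z)$ for all $z\in(0,1]$.*

*Proof.* We start with $W$. Koiso's Bochner formula [Koi1; Be, §12.H] gives
$$Q(h)\geq\int|h|^2-\langle\mathring Rh,h\rangle.$$
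On trace-free tensors the eigenvalues of $\mathring R$ are $\frac13+\lambda^++\lambda^-$, where $\lambda^\pm$ runs over the eigenvalues of the two halves of the Weyl curvature. By (1.6),
$$Q(h)\geq\tfrac13\int(1-x^{-3/2})|h|^2.$$
In particular $Q\geq0$. Then (2.1) and Lemma 2.1(a) give, with $r_1=r_0/2$,
$$Q(h)\geq2\int_{r\leq r_1}|h|^2-C\int_{r_1\leq r\leq r_0}|h|^2.$$
A convex combination of the last two inequalities proves the claim.

On $V$, the operator $L$ preserves Hermitian and anti-Hermitian tensors [Koi2; Be, 12.92–12.93]. On the former it is $\Delta_{\mathrm{Hodge}}+2$, acting on $(1,1)$-forms. On the latter it is a positive multiple of $\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$, acting on $T^{1,0}$-valued $(0,1)$-forms. So $L\geq0$. By Lemma 2.1(a) its spectrum below $\frac{11}5$ is discrete. It remains to show that an invariant form $\mu\in L^2$ with $\bar\partial\mu=\bar\partial^*\mu=0$ vanishes. This is a case of the $L^2$ Dolbeault lemma [Fu], and we give the argument.

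Test $L\mu=0$ against $f^2\mu$, where $f$ is a bounded truncation of $r^{-1}$ supported in the cusp. Lemma 2.1(a) gives $r^{-1}\mu\in L^2$. Take coordinates with $D=\{\zeta_1=0\}$, and put $y=-\log|\zeta_1|^2\asymp r^{-1}$. Then
$$g_V\asymp\frac{|d\zeta_1|^2}{|\zeta_1|^2y^2}+|d\zeta_2|^2.$$
The coefficients of $\mu$ in the frame $d\bar\zeta_i\otimes\{\zeta_1\partial_1,\partial_2\}$ are bounded by $C|\mu|/|\zeta_1|$. As $y\mu\in L^2(g_V)$, the form $\mu$ is square integrable on $X$ as a form with values in $T_X(-\log D)$. It is $\bar\partial$-closed across $D$, because $D$ has zero $H^1$-capacity.

By (A2), $\mu=\bar\partial\xi$ for an $H^1$ section $\xi$ of $T_X(-\log D)$. Hardy's inequality in the plane,
$$\int\frac{|\xi|^2}{|\zeta_1|^2y^2}\leq C\|\xi\|_{H^1}^2,$$
shows that $\xi\in L^2(g_V)$. By completeness, $\|\mu\|^2=\langle\xi,\bar\partial^*\mu\rangle=0$. ∎

### 2.3 Uniform invertibility

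We use weights $w$ on $W$ and $M$ which are comparable to $r^{-5/4}$ on the cusp or neck, to $x^s$ on $\{x\geq2\}$, and to $1$ elsewhere. Let $H^n_w$ have the norm $\sum_{j\leq n}\|w\nabla^jh\|_{L^2}$, taken for the *reference metric*, which is $g_z$ on $W$ and $g_V\#_\ell g_z$ on $M$. We fix $n=10$.

In the collapsed region, unwrapping the fiber over a unit ball gives a ball of bounded geometry that covers the original one about $r^{-1}$ times. The Sobolev inequality therefore gives, for $j\leq n-1$,
$$|\nabla^jh|\leq Cr^{3/4}\|h\|_{H^{n+2}_w}\ \text{ on the cusp or neck},\qquad|\nabla^jh|\leq Cx^{-s}\|h\|_{H^{n+2}_w}\ \text{ for }x\geq2.\tag{2.3}$$
For the same reason, products are bounded in $H^n_w$. The constants do not depend on $z$ or $\ell$.

**Proposition 2.3.** *There is $s\in(0,\frac1{10})$ such that, for $z\in(0,1]$ and $\ell$ small, the operators*
$$L\ \text{ on }W,\qquad L+\ell^{-1}\langle\cdot,\Theta_0\rangle\Theta_0\ \text{ on }M$$
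*are isomorphisms $H^{n+2}_w\to H^n_w$. Their inverses are bounded independently of $z$ and $\ell$.*

*Proof.* Let $\tilde Q$ be the quadratic form of the operator in question. We first claim that $\tilde Q(h)\geq c\|h\|^2$. On $W$ this is Lemma 2.2. On $M$, apply (2.1) with three functions. One is supported in the neck, and the other two are supported in $\{r\geq r_2\}$ on either side. Taking $r_2\ll r_0$ makes their gradients as small as we like. For small $\ell$, the metric is exactly $g_V$ or $g_z$ on the supports of the last two. The claim follows from Lemmas 2.1(b) and 2.2.

Apply (2.1) again, with two slowly varying functions, one of them supported where Lemma 2.1(a) applies. We obtain $\tilde Q(h)\geq\int\mathcal V|h|^2$, where $\mathcal V\geq c/2$ everywhere and $\mathcal V\geq2$ on a region $\{r\leq r_3,\ |t|\geq t_3\}$. Here $r_3$ is small, $t_3>1$, and both are independent of $z$ and $\ell$.

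Choose $w$ with $|d\log w|^2\leq\frac74$ on this region, which is compatible with $w\asymp r^{-5/4}$. Choose $s$ so small that $|d\log w|^2\leq c/4$ on $\{x\geq2\}$, and let $w$ be locally constant elsewhere. In particular $w$ is constant on the support of $\Theta_0$. Then
$$\tilde Q(w^{-1}f,wf)=\tilde Q(f)-\int|d\log w|^2|f|^2\geq c'\|f\|^2.$$
Since the curvature is bounded, the left side also controls $\|f\|_{H^1}^2$. The Lax-Milgram lemma and local elliptic estimates finish the proof. ∎

### 2.4 The nonlinear equation

We use the Bianchi gauge
$$\Phi_g(h)=E(g+h)+\delta^*_{g+h}\big(\delta_gh+\tfrac12d\operatorname{tr}_gh\big).$$
Its linearization at $h=0$ is $\frac12L_g$, up to a zero order term linear in $E(g)$. Suppose $\Phi_g(h)=0$ with $g$ real and $h$ real and small in $H^{n+2}_w$. Then $g+h$ is Einstein [Bi1, Lemma I.1.4]. Indeed, the $1$-form in parentheses is in $L^2$ and is annihilated by $\nabla^*\nabla-\operatorname{Ric}(g+h)$, while $\operatorname{Ric}(g+h)<0$.

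Now let $g$ be $C^{n+2}$-close to the reference metric, with $E(g)$ small in $H^n_w$. We allow $g$ to be complex valued. By Proposition 2.3 and the contraction mapping principle, the equation
$$\Phi_g(h)=0\ \text{ on }W,\qquad\text{or}\qquad\Phi_g(h)+\tfrac12\ell^{-1}\langle h,\Theta_0\rangle\Theta_0=0\ \text{ on }M,\tag{2.4}$$
has a unique small solution, and $\|h\|_{H^{n+2}_w}\leq C\|E(g)\|_{H^n_w}$. The smallness required does not depend on $z$ or $\ell$. The solution depends continuously on parameters, and holomorphically on holomorphic ones. In our applications, interior elliptic estimates extend (2.3) to all derivatives.

## 3. Lowering the charge

In this section we prove Theorem 0.4. Constants are independent of $z\in(0,1]$.

### 3.1 Deforming the conformal infinity

**Lemma 3.1.** *There are $k>0$ and a nonzero $\Gamma$-invariant, trace-free symmetric tensor $\Psi$ on $H$ such that*
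$$\operatorname{div}\Psi=\operatorname{div}J\Psi=0,\qquad\mathcal L_T\Psi=-kJ\Psi.$$

*Proof.* Since $N$ has positive degree, $K_D^2\otimes N^j$ has nonzero $\Gamma_0$-invariant holomorphic sections when $j$ is a large multiple of $|\Gamma_0|$. The group $\Gamma/\Gamma_0$ acts on them by an antilinear involution. Let $\phi\neq0$ be a fixed section. View it as a horizontal holomorphic quadratic differential on $N^{-1}$, homogeneous of degree $j$ along the fibers. On $Y$ it satisfies $\mathcal L_T\phi=ik\phi$ with $k=j\kappa$. Take $\Psi=\operatorname{Re}\phi$. The divergence conditions express that $\phi$ is holomorphic. ∎

Normalize $\Psi$ so that $|\Psi|^2$ has mean $4$ on $Y$. The metrics $\gamma e^{\varepsilon\Psi}$ all have area form $d\eta$. With $\chi=\chi_0(x-2)$ and the functions $a,b$ of $g_z$, put
$$g^{\mathrm{app}}(\varepsilon)=dt^2+a^2\eta^2+b^2\gamma e^{\varepsilon\chi\Psi}.$$

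**Proposition 3.2.** *For complex $\varepsilon$ with $|\varepsilon|\leq cz^s$, there is a holomorphic family $g(\varepsilon)=g^{\mathrm{app}}(\varepsilon)+h(\varepsilon)$ with*
$$g(0)=g_z,\qquad E(g(\varepsilon))=0,\qquad\|h(\varepsilon)\|_{H^{n+2}_w}\leq C|\varepsilon|z^{-s}.$$
*It has a cusp whose charge $p(\varepsilon)$ is holomorphic and satisfies $|p(\varepsilon)-P_0|\leq C|\varepsilon|z^{-s}$. For real $\varepsilon$ it is a complete metric with a Poincaré-Einstein end, of conformal infinity $[\frac4{3z}\eta^2+\gamma e^{\varepsilon\Psi}]$.*

*Proof.* We have $g^{\mathrm{app}}-g_z=O(|\varepsilon|)$, and $E(g^{\mathrm{app}})$ vanishes for $x\leq2$. For $x\geq3$ we have $\sigma=0$, so by (1.2) and (1.3) the error comes only from $K_t+1$ and $A$. These are $O(|\varepsilon|)$ on $Y$. In an orthonormal frame they are divided by $b^2$, $ab$ or $a^2$, each of which is at least $cx$. Hence $E(g^{\mathrm{app}})=O(|\varepsilon|/x)$, and
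$$\|E(g^{\mathrm{app}})\|_{H^n_w}^2\leq C|\varepsilon|^2\int_2^\infty x^{2s-2}\,\frac{x^2}{P}\,\frac{dx}x\leq C|\varepsilon|^2z^{-2s}.$$
So (2.4) has a solution $h(\varepsilon)$. The equation $E(g(\varepsilon))=0$ holds for real $\varepsilon$, and for complex $\varepsilon$ by analytic continuation.

On the cusp, (2.3) and the equation give $h=O(r^{3/4})$ and $L_{\hat g}h=O(r^{3/2})$. Lemma A.1 yields the expansion of Definition 1.1 and the bound on $p$. The function $p$ is a uniform limit of holomorphic functions. The behavior at the other end is Lemma B.1. ∎

### 3.2 The first order term

Take $\gamma_t=\gamma e^{\varepsilon u(t)\Psi}$ in (1.1). To first order in $\varepsilon$,
$$\sigma=\tfrac\varepsilon2u'\Psi,\qquad A=-\tfrac\varepsilon2kuJ\Psi.\tag{3.1}$$
The variation of $K_t$ is a multiple of $\operatorname{div}\operatorname{div}\Psi$, so it vanishes. The tensor $ub^2\Psi$ is trace-free and divergence-free for $g_z$. Thus (1.2) and (1.3) give
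$$L(ub^2\Psi)=\Big(-\frac{(ab^2u')'}{ab^2}+\Big(\frac{k^2}{a^2}-\frac k{b^2}\Big)u\Big)b^2\Psi.\tag{3.2}$$
Since $L$ is symmetric, it commutes with the orthogonal projection onto tensors $f(t)b^2\Psi$. By Proposition 2.3, $\partial_\varepsilon h(0)$ has this form. Therefore
$$\partial_\varepsilon g(0)=ub^2\Psi,$$
where $u$ makes (3.2) vanish and $u\to1$ as $t\to+\infty$. As $t\to-\infty$, $u$ decays faster than every power of $r$, because $\Psi$ has zero circle average (see the proof of Lemma A.1). In particular $p'(0)=0$.

**Lemma 3.3.** *We have $|u'|<ku/a$ everywhere, and*
$$I:=\int_{-\infty}^{\infty}\frac{2P}a\Big(\frac{k^2u^2}{a^2}-u'^2\Big)dt\geq c>0.$$

*Proof.* Put $v_\pm=b^2(ku\pm au')$, so that $v_++v_-=2kb^2u$. Using (3.2) and $(b^2)'=Pa$, we find
$$v_+'=\frac kav_++ka(P-1)u,\qquad v_-'=-\frac kav_-+ka(P+1)u.$$
The second equation integrates to
$$v_-(t)=\int_{-\infty}^te^{-\int_\tau^tk/a}\,ka(P+1)u\,d\tau.\tag{3.3}$$

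Fix $x_1>1$, independent of $z$, such that $a^2<kb^2$ for $x\leq x_1$. On this region the maximum principle shows that $u$ and $u'$ have the same constant sign. Suppose for the moment that it is positive, so that $v_+>0$ there. As long as $u$ stays positive, $v_+$ stays positive because $P\geq1$, and $v_->0$ by (3.3). Hence $u$ never vanishes. The same argument applies to $-u$, and the limit $u\to1$ shows that the sign is indeed positive. So $v_\pm>0$ everywhere, which is the first claim.

Fix $1<x_2<x_3<x_1$. We have $|u'/u|\leq k/a$ and $\int_{x\geq x_2}dt/a\leq C$. Since $u\to1$, it follows that $u\geq c$ for $x\geq x_2$. On $\{x_3\leq x\leq x_1\}$ we get $v_+\geq kb^2u\geq c$, and $v_-\geq c$ by (3.3). The integrand of $I$ equals $2Pv_+v_-/(a^3b^4)$, and the lower bound follows. ∎

### 3.3 The second order term

**Proposition 3.4.** *The integral $I$ is finite, and for $|\varepsilon|\leq\frac c2z^s$,*
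$$p(\varepsilon)^2=1+z-I\varepsilon^2+O(|\varepsilon|^3z^{-3s}).$$

*Proof.* The remainder is bounded by Cauchy's estimate, so we only have to compute the coefficient $p_2$ of $\varepsilon^2$ in $p(\varepsilon)$. For this we fix $z$ and compare $g(\varepsilon)$ with
$$\tilde g(\varepsilon)=(1+\varepsilon^2\alpha)dt^2+(1+\varepsilon^2\beta)a^2\eta^2+(1+\varepsilon^2\psi)b^2\gamma e^{\varepsilon u\Psi}.$$
The two families agree to first order, so $g-\tilde g=\varepsilon^2\theta+O(\varepsilon^3)$ on compact sets. Choose the functions $\alpha,\beta,\psi$ of $t$ so that $\theta$ is $L^2$-orthogonal to $dt^2$, $\eta^2$ and $\gamma$ on every slice. Then
$$E(\tilde g)=-\varepsilon^2DE(\theta)+O(\varepsilon^3),$$
where $DE$ is the linearization at $g_z$.

The combinations of $dt^2,\eta^2,\gamma$ with coefficients depending on $t$ are exactly the tensors invariant under all local isometries of $(Y,\eta^2+\gamma)$. The formal adjoint of $DE$ therefore preserves them. Hence $DE(\theta)$ is orthogonal to them, and the mean over $Y$ of $E_{00}(\tilde g)-E_{11}(\tilde g)$ is $O(\varepsilon^3)$.

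After a change of the variable $t$, the metric $\tilde g$ has the form (1.1). Its function $q$ is $z+\varepsilon^2q_2+O(\varepsilon^3)$, where
$$q_2=\frac{2P}{b^2}\Big(\frac{(\psi b^2)'}a-\frac P2(\alpha+\beta)\Big)-z\psi.$$
Averaging (1.5) over $Y$ and using (3.1), we obtain
$$q_2'=\frac{2P}a\Big(\frac{k^2u^2}{a^2}-u'^2\Big).$$

It remains to find the limits of $q_2$. The functions $\alpha,\beta,\psi$ are the averaged components of
$$\tfrac12\partial_\varepsilon^2h(0)+\tfrac12(\chi^2-u^2)b^2\Psi^2.$$
As $t\to+\infty$, they tend to $0$ with their derivatives, while $P^2/b^2$ and $P/a$ stay bounded. So $q_2\to0$. As $t\to-\infty$, the cusp expansion, which is uniform in $\varepsilon$, gives $\alpha,\beta,\psi\to0$ and $(\psi b^2)'/a\to p_2$. So $q_2\to2P_0p_2$. We conclude that $2P_0p_2=-I$. ∎

*Proof of Theorem 0.4.* Put $\varepsilon=\tau\sqrt{z/I}$ with $|\tau|\leq2$. By Lemma 3.3, $|\varepsilon|\leq C\sqrt z$, which lies in the range of Proposition 3.4 when $z$ is small. Then
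$$p(\varepsilon)^2-1=z\big(1-\tau^2+O(z^{1/2-3s})\big).$$
For small $z$, Rouché's theorem gives exactly one zero with $|\tau-1|<\frac12$, and it is simple. It is real, since $p$ is real on the real axis. As $p$ is close to $P_0$, we have found a real $\varepsilon_*$ with
$$p(\varepsilon_*)=1,\qquad p'(\varepsilon_*)\neq0,\qquad0<\varepsilon_*\leq C\sqrt z.\tag{3.4}$$
This proves the theorem. ∎

## 4. The degenerating families

### 4.1 The balancing condition

Let $\tilde\Theta$ be $\Theta$ multiplied by a cutoff function of $r$, equal to $1$ for $r\leq r_0/2$ and to $0$ for $r\geq r_0$. Pairings in this subsection are taken with $\hat g_\ell$ and extended bilinearly. We write $|Y|$ for the volume of $(Y,\eta^2+\gamma)$.

**Lemma 4.1.** *Let $g$ be Einstein with a cusp of charge $p$, and put $G=g_V\#_\ell g$. Suppose that $|\nabla^jh|\leq\nu r^{3/4}$ on the neck for $j\leq2$, with $\nu$ small. Then $\langle E(G+h),\tilde\Theta\rangle$ and $\langle\Phi_G(h),\tilde\Theta\rangle$ are both equal to*
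$$-|Y|\,\ell^2\big(p-1+O(\nu+\ell^{\delta/2})\big).$$

*Proof.* The volume form is $r\,dt\,d\mathrm{vol}_Y$, and $r\cosh^{-2}t=\ell^2/r$. We treat in turn the terms of order $0$, $1$ and at least $2$ in $h$.

Between the transition zones, $E(G)=O(r^2)$ contributes $O(\ell^2\int r\,dt)=O(\ell^{5/2})$. In the transition zone on the side of $W$,
$$G=\hat g+\chi e^{t_W}(\alpha\,dt^2+\beta\,r^2\eta^2+p\gamma)+O(r^{1+\delta}).$$
Put $\psi=\chi pe^{t_W}$. By (1.4),
$$E_{00}-E_{11}=-(\psi''-\psi')+O(r^{1+\delta}),$$
since $\alpha$ and $\beta$ only enter at order $r^2$. The contribution of this zone is
$$-|Y|\ell^2\int(\psi''-\psi')e^{-t_W}dt_W+O(\ell^{2+\delta/2})=-|Y|\ell^2p+O(\ell^{2+\delta/2}),$$
because the integrand is $(\psi'e^{-t_W})'$. The other zone contributes the same expression with $p$ replaced by $-1$, by Proposition 1.2.

For the product collar, the formal adjoints of the linearizations of $E$ and $\Phi$ both annihilate $\Theta$. This is because $L_0\Theta=0$ and $\Theta$ is divergence-free. By (1.7), the corresponding adjoints at $G$ send $\tilde\Theta$ to $O(r\cosh^{-2}t)$. This bound also covers the cutoff region, where $r\asymp1$. The linear term is therefore at most
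$$C\nu\ell^2\int r^{3/4}dt\leq C\nu\ell^2.$$

The remaining terms are pointwise at most $C\nu^2r^{3/2}$. They contribute at most $C\nu^2\ell^2\int r^{1/2}dt\leq C\nu^2\ell^2$. ∎

**Remark 4.2.** Suppose that along a sequence $\ell\to0$ there are Einstein metrics $G+h$ as in the lemma, with $\nu\to0$. Then $p=1$, that is, the two charges add up to zero. In particular, no explicit metric $g_z$ with $z>0$ can be joined to $g_V$ in this way.

### 4.2 Proof of Theorem 0.3

Fix $z$ small, and let $\mathcal B$ be a small closed complex disc centered at $\varepsilon_*$ in which $p-1$ has no other zero. For $\varepsilon\in\mathcal B$ put
$$G_{\ell,\varepsilon}=g_V\#_\ell g(\varepsilon).$$
By Proposition 3.2 and (3.4), this differs from the reference metric $g_V\#_\ell g_z$ by $O(z^{1/2-s})$. It is therefore close enough for Section 2.4 to apply. By Section 1.5,
$$\|E(G_{\ell,\varepsilon})\|_{H^n_w}^2\leq C\Big(r^2\,r^{-5/2}\,r\,\big|_{r=\ell^{1/2}}+\int_{r\lesssim\ell^{1/2}}r^{5/2}dt\Big)\leq C\ell^{1/4}.$$
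For small $\ell$, we obtain a solution $h_{\ell,\varepsilon}$ of (2.4) with norm at most $C\ell^{1/8}$. It satisfies
$$\Phi_{G_{\ell,\varepsilon}}(h_{\ell,\varepsilon})=-\tfrac12c(\ell,\varepsilon)\Theta_0,\qquad c(\ell,\varepsilon):=\ell^{-1}\langle h_{\ell,\varepsilon},\Theta_0\rangle.$$
Identify the glued manifolds with the interior of $M$ by stretching the variable $t$ inside the neck. Then $h_{\ell,\varepsilon}$ and $c(\ell,\varepsilon)$ are continuous in $(\ell,\varepsilon)$ and holomorphic in $\varepsilon$. They are real for real $\varepsilon$.

Pair the equation with $\tilde\Theta$. We have $\langle\Theta_0,\tilde\Theta\rangle=C_0\ell$ with $C_0>0$ fixed. By (2.3), Lemma 4.1 applies with $\nu=C\ell^{1/8}$. Hence
$$\frac{c(\ell,\varepsilon)}\ell\longrightarrow\frac{2|Y|}{C_0}\big(p(\varepsilon)-1\big)\quad\text{as }\ell\to0,\text{ uniformly on }\mathcal B.$$
By (3.4) and Rouché's theorem, $c(\ell,\cdot)$ has exactly one zero $\varepsilon(\ell)$ in $\mathcal B$ for every small $\ell$. This zero is real, depends continuously on $\ell$, and tends to $\varepsilon_*$. Define
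$$g_\ell=G_{\ell,\varepsilon(\ell)}+h_{\ell,\varepsilon(\ell)}.$$

By Section 2.4, $g_\ell$ is Einstein. By Lemma B.1, it is Poincaré-Einstein and depends continuously on $\ell$ up to the boundary. Its conformal infinity satisfies
$$\Big[\tfrac4{3z}\eta^2+\gamma e^{\varepsilon(\ell)\Psi}\Big]\longrightarrow\mathfrak c:=\Big[\tfrac4{3z}\eta^2+\gamma e^{\varepsilon_*\Psi}\Big]\quad\text{in }C^\infty.$$

The correction $h_{\ell,\varepsilon(\ell)}$ tends to zero uniformly with all derivatives. So $g_\ell$ converges smoothly to $g_V$ on compact subsets of $V$, and to $g(\varepsilon_*)$ on compact subsets of $W$. Both limits are complete. Between them lies the neck, whose length is comparable to $|\log\ell|$, whose curvature is bounded, and whose central fibers have length $O(\ell)$.

Finally, the $L^2$ norm of the Weyl curvature is bounded. On the neck and on $V$ this holds because curvature and volume are bounded. Near the boundary it follows from conformal invariance and the $C^2$ bound of Lemma B.1. By Anderson's Gauss-Bonnet formula [An1], the renormalized volume is a fixed linear combination of $\chi(M)$ and the square of this norm. It is therefore bounded. ∎

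## Appendix A. Asymptotics in the cusp

### A.1 Solutions of the linearized equation

**Lemma A.1.** *Let $\delta\in(0,\frac12)$ satisfy $(1+\delta)(2+\delta)<2+\lambda_1$. Suppose that $h=O(r^{3/4})$ and $L_{\hat g}h=O(r^{3/2})$ on the cusp. Then*
$$h=r(\alpha\,dt^2+\beta\,r^2\eta^2+p\gamma)+O(r^{1+\delta}).$$
*The constants $\alpha,\beta,p$ and the remainder are bounded linearly by the constants in the hypotheses. Likewise, a function with $f=O(r^{3/4})$ and $(\Delta+2)f=O(r^{3/2})$ equals $cr+O(r^{1+\delta})$.*

*Proof.* We have $|\mathcal L_T^jh|\leq Cr^j\sum_{i\leq j}|\nabla^ih|$ for every $j$. So $h$ differs from its circle average $\bar h$ by $O(r^j)$ for every $j$. Moreover $L_0\bar h=O(r^{3/2})$.

Decompose $\bar h$ according to (2.2). A coefficient $f$ of $dt^2$, $r^2\eta^2$ or $\gamma$ tends to zero and satisfies $f''+f'-2f=O(e^{3t/2})$. Hence $f=ce^t+O(e^{3t/2})$. The $L^2(D)$ norm $f$ of the complementary part tends to zero and satisfies, weakly,
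$$f''+f'-(2+\lambda_1)f\geq-Ce^{3t/2}.$$
The maximum principle gives $f\leq Ce^{(1+\delta)t}$. Elliptic estimates give the pointwise bounds. The scalar case is identical. ∎

### A.2 Proof of Proposition 1.2

Full expansions of $g_V$ are known [RZ, JS]. We derive the statement we need in our coordinates.

Let $s_D$ be the defining section of $\mathcal O(D)$. Choose an invariant Hermitian metric on $\mathcal O(D)$ whose curvature restricts to $\kappa\,\mathrm{vol}_\gamma$ on $D$, and put $y=-\log|s_D|^2$. Choose an invariant volume form $\Omega$ such that
$$\vartheta=i\partial\bar\partial\log(\Omega/|s_D|^2)$$
extends to a Kähler form on $X$ with $\vartheta|_D=\mathrm{vol}_\gamma$. To find it, start from any Kähler form in $2\pi c_1(K_X+D)$ and extend the required potential from $D$. Add $C|s_D|^2$, take a regularized maximum with $C'+c\log|s_D|^2$, and average over $\Gamma$.

Let $F$ be the function of Section 1.3 for $z=0$. For large $y$, let $\mathcal K(y)$ solve
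$$x=1+\kappa\mathcal K',\qquad2\kappa^2\mathcal K''=F(x),\qquad x\nearrow1\text{ as }y\to\infty.$$
Then $\mathcal K'=O(1/y)$ and $\mathcal K''\asymp y^{-2}$. Since $\frac d{dx}(xF)=2x(x-1)$, the function $x\mathcal K''$ is a constant multiple of $e^{\mathcal K}$. After scaling the Hermitian metric so that $y$ is large everywhere,
$$\omega_0=\vartheta+i\partial\bar\partial\mathcal K(y)$$
is a complete Kähler form on $V$.

Identify a neighborhood of $D$ equivariantly with a neighborhood of the zero section of $N$, by a map whose normal derivative is the identity. Then $\omega_0$ agrees up to $O(e^{-y/3})$ with the metric
$$\frac{dx^2}F+F\eta^2+x\gamma,\qquad x<1.$$
This is a cusp with $1-x=r+O(r^2)$ and $r\asymp1/y$, so its charge is $-1$.

We have $\operatorname{Ric}(\omega_0)+\omega_0=i\partial\bar\partial f$ with
$$f=\log\frac{e^{\mathcal K}\Omega}{|s_D|^2\omega_0^2}.$$
The volume form induced on $D$ by $\Omega/|s_D|^2$ has Ricci form $-\mathrm{vol}_\gamma$, so it is a constant multiple of $\mathrm{vol}_\gamma$. After scaling $\Omega$, we therefore have $f=O(e^{-y/3})$.

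By [CY, Kob], the Kähler-Einstein form is $\omega_0+i\partial\bar\partial\varphi$, where
$$(\omega_0+i\partial\bar\partial\varphi)^2=e^{\varphi+f}\omega_0^2.$$
Here $\varphi$ is bounded with all derivatives, and the two forms are uniformly equivalent. The solution $\varphi$ is unique, hence invariant.

Write the equation as $\tilde\Delta\varphi-\varphi=f$, where
$$\tilde\Delta=\int_0^1\operatorname{tr}_{\omega_0+\tau i\partial\bar\partial\varphi}i\partial\bar\partial\,d\tau$$
is uniformly elliptic with bounded coefficients. For small $\delta'>0$ the function $r^{\delta'}$ is a barrier. The Omori-Yau maximum principle and Schauder estimates give $\varphi=O(r^{\delta'})$.

The equation also reads $(\Delta+2)\varphi=-2f+O(|\nabla^2\varphi|^2)$, where $\Delta$ is the nonnegative Riemannian Laplacian of $\omega_0$. Every $r^{\mu}$ with $0<\mu<1$ is a barrier for $\Delta+2$ deep in the cusp. After finitely many iterations, $\varphi=O(r^{3/4})$ and $(\Delta+2)\varphi=O(r^{3/2})$. By Lemma A.1, $\varphi=cr+O(r^{1+\delta})$.

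The horizontal part of $i\partial\bar\partial r$ is proportional to $dr/dy=O(r^2)$. So $\varphi$ changes the constants $\alpha$ and $\beta$ of Definition 1.1, but not the charge. ∎

## Appendix B. Behavior at the conformal boundary

Fix $z>0$ and let $\varepsilon$ be real. With $\rho=x^{-1/2}$, the metric $\rho^2g^{\mathrm{app}}(\varepsilon)$ is smooth up to $\{\rho=0\}$.

**Lemma B.1.** *For $g=g(\varepsilon)$ and for $g=G_{\ell,\varepsilon}+h_{\ell,\varepsilon}$, the metric $\rho^2g$ is $C^{2,1/2}$ up to the boundary and has the same boundary value as $\rho^2g^{\mathrm{app}}(\varepsilon)$. Near the boundary, the bounds are locally uniform in $\varepsilon$ and uniform in $\ell$. Consequently $\rho^2g$ depends continuously on the parameters in $C^2$.*

*Proof.* We use the following case of [Le, Proposition 6.5]. Consider a smoothly conformally compact $4$-dimensional metric whose curvature tends to a negative constant. If $h=O(\rho^{\delta_0})$ and $Lh=O(\rho^{\delta_1})$ with $\delta_0,\delta_1\in(0,3)$, then $h=O(\rho^{\delta_1})$. The corresponding estimates are stable under small changes of the metric. We apply this to $g^{\mathrm{app}}(\varepsilon)$, after cutting off near the boundary.

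By (2.3), $h(\varepsilon)=O(\rho^{2s})$. Its equation has the form
$$Lh=-2E(g^{\mathrm{app}})+O(\rho^2|h|)+\text{quadratic terms}.$$
By the proof of Proposition 3.2, $\rho^{-2}E(g^{\mathrm{app}})$ has smooth components up to the boundary in an orthonormal frame. Iterating Lee's result gives $h=O(\rho^2)$.

The indicial roots of $L$ are $0$, $3$, $-1$, $4$ and $\frac12(3\pm\sqrt{33})$. As $2$ is not among them, there is a tensor $h^{(2)}$ with smooth components such that
$$L(\rho^2h^{(2)})=-2E(g^{\mathrm{app}})+O(\rho^3).$$
One more application gives $h(\varepsilon)=\rho^2h^{(2)}+O(\rho^{5/2})$.

Near the boundary, $h_{\ell,\varepsilon}$ solves an equation of the same form with no inhomogeneous term. So $h_{\ell,\varepsilon}=O(\rho^{5/2})$. These bounds include all covariant derivatives, which gives the $C^{2,1/2}$ estimate. Continuity in $C^2$ follows by interpolation from continuity on compact sets. ∎

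By [CDLS], a $4$-dimensional Einstein metric with a $C^2$ compactification and smooth conformal infinity has a smooth compactification in suitable coordinates. This applies to all the Einstein metrics with a Poincaré-Einstein end constructed above.

## References

[AOS] C. A. Alvarado, T. Ozuch, D. A. Santiago, *Families of degenerating Poincaré-Einstein metrics on $\mathbb R^4$*, arXiv:2206.07993.

[An1] M. T. Anderson, *$L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds*, Math. Res. Lett. 8 (2001).

[An2] M. T. Anderson, *Geometric aspects of the AdS/CFT correspondence*, IRMA Lect. Math. Theor. Phys. 8 (2005).

[An3] M. T. Anderson, *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. 73 (2006).

[An4] M. T. Anderson, *A survey of Einstein metrics on 4-manifolds*, arXiv:0810.4830.

[Ba] R. Bamler, *Construction of Einstein metrics by generalized Dehn filling*, J. Eur. Math. Soc. 14 (2012).

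[Be] A. Besse, *Einstein manifolds*, Springer, 1987.

[Bi1] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).

[Bi2] O. Biquard, *Désingularisation de métriques d'Einstein I*, Invent. Math. 192 (2013).

[CDLS] P. Chruściel, E. Delay, J. M. Lee, D. Skinner, *Boundary regularity of conformally compact Einstein metrics*, J. Differential Geom. 69 (2005).

[CEJM] A. Chamblin, R. Emparan, C. Johnson, R. Myers, *Large N phases, gravitational instantons and the nuts and bolts of AdS holography*, Phys. Rev. D 59 (1999).

[Cr] G. Craig, *Dehn filling and asymptotically hyperbolic Einstein manifolds*, Comm. Anal. Geom. 14 (2006).

[CY] S.-Y. Cheng, S.-T. Yau, *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. 33 (1980).

[FHJ] X. Fu, H.-J. Hein, X. Jiang, *A continuous cusp closing process for negative Kähler-Einstein metrics*, arXiv:2401.11468.

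[Fu] A. Fujiki, *An $L^2$ Dolbeault lemma and its applications*, Publ. RIMS 28 (1992).

[JS] X. Jiang, Y. Shi, *Asymptotic expansions of complete Kähler-Einstein metrics with finite volume on quasi-projective manifolds*, arXiv:1809.06504.

[Kob] R. Kobayashi, *Kähler-Einstein metric on an open algebraic manifold*, Osaka J. Math. 21 (1984).

[Koi1] N. Koiso, *Nondeformability of Einstein metrics*, Osaka J. Math. 15 (1978).

[Koi2] N. Koiso, *Einstein metrics and complex structures*, Invent. Math. 73 (1983).

[Le] J. M. Lee, *Fredholm operators and Einstein metrics on conformally compact manifolds*, Mem. Amer. Math. Soc. 183 (2006).

[LL] M. Li, H. Liu, *Poincaré-Einstein 4-manifolds with cusps*, arXiv:2605.25462.

[MQ] J. Maldacena, X.-L. Qi, *Eternal traversable wormhole*, arXiv:1804.00491.

[Oz] T. Ozuch, *Noncollapsed degeneration of Einstein 4-manifolds I, II*, Geom. Topol. 26 (2022).

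[PP] D. Page, C. Pope, *Inhomogeneous Einstein metrics on complex line bundles*, Class. Quantum Grav. 4 (1987).

[RZ] F. Rochon, Z. Zhang, *Asymptotics of complete Kähler metrics of finite volume on quasiprojective manifolds*, Adv. Math. 231 (2012).

[Ti] G. Tian, *Degeneration of Kähler-Einstein manifolds I*, Proc. Sympos. Pure Math. 54 (1993).

[TY] G. Tian, S.-T. Yau, *Existence of Kähler-Einstein metrics on complete Kähler manifolds and their applications to algebraic geometry*, in Mathematical aspects of string theory, World Scientific, 1987.
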